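\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}

\begin{document}

\title{Sharp Gehring link inequalities for tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Gehring's link problem with area replaced by the volume of a tube of any prescribed radius. Let $A$ be a compact subset of Euclidean or hyperbolic $n$-space which is linked, at distance at least $\rho$, with a compact set of dimension at most $n-k-1$, where $k\ge1$. We show that every tube around $A$ is at least as large as the corresponding tube around a round $k$-sphere of radius $\rho$, and that equality for one radius characterizes this sphere. No regularity is assumed, and even linking numbers are allowed. Sharp bounds for the mean width, the Minkowski content and the filling radius follow.
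\end{abstract}
\maketitle

\section{Introduction}

In 1973 Gehring asked for a proof that two linked Jordan curves $A,B\subset\R^3$ with $\dist(A,B)\ge\rho$ satisfy
\begin{equation}\label{gehring}
\operatorname{length}(A)\ge2\pi\rho
\end{equation}
(cf.\ \cite[Problem 7.22]{HL}). Solutions were given by Edelstein and Schwarz \cite{ES} and by Osserman \cite{O}, among others. For linked spheres or cycles $A^k,B^{n-k-1}\subset\R^n$, the sharp inequality
\begin{equation}\label{gage}
\vol_k(A)\ge\vol_k(\Sp^k)\,\rho^k
\end{equation}
is due to Gage \cite{Ga} and to Bombieri and Simon \cite{BS}. Gromov \cite[\S8]{G1} derived it by projecting $A$ radially from the points of $B$ and applying a waist inequality to the resulting family of cycles.

In codimension one, sharp area inequalities are usually limits of stronger statements about neighborhoods, such as the Brunn--Minkowski inequality. In higher codimension few statements of this kind are available. The principal one is Gromov's waist theorem \cite{G2} (see also Memarian \cite{M}): every continuous map $\Sp^m\to\R^{m-k}$ has a fiber whose tubes are at least as large as those of a great $k$-sphere. Karasev and Volovikov \cite{KV} extended it to manifold targets. Such a strengthening is not automatic. Akopyan and Karasev \cite{AK} showed that the tube form of the waist inequality fails for a wide class of radial measures.

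This leads to the question whether (\ref{gehring}) and (\ref{gage}) hold for tubes. The known inequalities do not decide it, since a long curve can run close to itself and have a small tube. We have not found the question treated in the literature, even for curves in $\R^3$.

We answer it affirmatively for all $k\ge1$, in every codimension and for every radius. Throughout, $M$ is $\R^n$ or $\mathbb H^n$, and $1\le k\le n-1$. Write $T_r(A):=\{x:\dist(x,A)<r\}$. Let $S^k_\rho$ be a round sphere of radius $\rho$ in a totally geodesic $(k+1)$-plane of $M$, and set
\[
\cV_k(\rho,r):=\vol T_r(S^k_\rho).
\]
Fix a global orthonormal frame on $M$. For disjoint compact sets $A,B\subset M$, the \emph{Gauss map} $G:A\times B\to\Sp^{n-1}$ sends $(a,b)$ to the initial direction of the geodesic from $b$ to $a$. We call $A$ and $B$ \emph{linked} if $G$ induces a nonzero map on integral \v Cech cohomology in degree $n-1$. This holds for the supports of two polyhedral cycles with nonzero linking number over $\mathbb Z$ or over any field. By $\dim$ we mean covering dimension.

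\begin{theorem}\label{main}
Let $A,B\subset M$ be linked compact sets with $\dim B\le n-k-1$ and $\dist(A,B)\ge\rho>0$.
\begin{itemize}
\item[(a)] For every $r>0$,
\begin{equation}\label{tube}
\vol T_r(A)\ge\cV_k(\rho,r).
\end{equation}
\item[(b)] If equality holds for one $r>0$, then $A$ is congruent to $S^k_\rho$ and its center belongs to $B$.
\end{itemize}
\end{theorem}

Two features of the statement deserve mention.
\begin{itemize}
\item The set $A$ is an arbitrary compact set, and overlapping parts of its tube are counted once. The radius $r$ may be much larger than $\rho$.
\item The proofs in \cite{G2,M,KV} rest on Borsuk--Ulam theorems, and hence on $\mathbb Z_2$ coefficients. Theorem \ref{main} also covers even linking numbers, so we use a different method.
\end{itemize}

\begin{example}
Let $A,B\subset\R^3$ be rectifiable closed curves with nonzero linking number and $\dist(A,B)\ge\rho$. For $0<r\le\rho$, Theorem \ref{main} and Hotelling's inequality (cf.\ \cite{JS}) give
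\[
2\pi^2\rho r^2\le\vol T_r(A)\le\pi r^2\operatorname{length}(A).
\]
Thus each of these radii already yields (\ref{gehring}).
\end{example}

By Alexander duality, the set $B$ can be removed from the statement.

\begin{theor em}\label{fill}
Let $A\subset M$ be compact, let $\mathbb F$ be a field, and let $0<a<b$. If the map $H_k(T_a(A);\mathbb F)\to H_k(T_b(A);\mathbb F)$ is nonzero, then
\[
\vol T_r(A)\ge\cV_k(b-a,r-a),\qquad\forall\,r>a.
\]
In particular, if $\vol T_r(A)<\cV_k(\rho,r)$ for a single $r$, then every $k$-cycle in $A$ with coefficients in $\mathbb F$ bounds in $T_\rho(A)$.
\end{theorem}

The last assertion is a bound for the ambient filling radius, and $A=S^k_\rho$ shows that it is sharp. The two limits $r\to0$ and $r\to\infty$ of (\ref{tube}) read as follows.

\begin{corollary}\label{limits}
In Theorem \ref{main}, let $M=\R^n$. Then the lower $k$-dimensional Minkowski content of $A$ is at least $\vol_k(\Sp^k)\rho^k$, and the mean width of $A$ satisfies
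\[
w(A)\ge w(S^k_\rho)=2\rho\,\frac{\Gamma(\frac{k+2}2)\,\Gamma(\frac n2)}{\Gamma(\frac{k+1}2)\,\Gamma(\frac{n+1}2)}.
\]
\end{corollary}

For $k$-rectifiable $A$, the first assertion is (\ref{gage}), by \cite[3.2.39]{F}.

We now describe the proof and its sources. As in \cite{G1}, we look at $A$ from each $b\in B$ and obtain compact sets $E_b\subset\Sp^{n-1}$. We evolve each $E_b$ by a set-theoretic $k$-dimensional mean curvature flow. This is a variant of the flow of Ambrosio and Soner \cite{AS}, defined here as a hull in the manner of Harvey and Lawson \cite{HaL}. A Morse index count of the type used by Sha \cite{S}, Wu \cite{Wu} and White \cite{Wh} shows that one of these flows never vanishes. A parabolic form of the Heintze--Karcher comparison \cite{HK} for the distance function then shows that its initial set has large tubes. Finally, a theorem of Csik\'os \cite{C1,C2} carries this estimate back to $A$.

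Section \ref{s2} collects facts on distance functions and tubes. Hulls are studied in Section \ref{s3}. The results above are proved in Section \ref{s4}, and Section \ref{s5} contains examples. A lemma on \v Cech cohomology is recorded in Appendix \ref{app}.

\section{Distance functions and tubes}\label{s2}

From now on $m:=n-1$, and $\Sp^m\subset\R^{m+1}$ is the unit sphere.

\subsection{Distance functions on the sphere}
Let $E\subset\Sp^m$ be nonempty and compact, and let $d=\dist(\cdot,E)$. On $\{0<d<\pi/2\}$, the function $d$ is locally semiconcave and $|\nabla d|=1$ a.e. By Alexandrov's theorem it has a second order Taylor expansion at almost every point. We write $\nabla^2d$ and $\Delta d$ for these pointwise derivatives. The singular part of the distributional Laplacian is a nonpositive measure, so
\begin{equation}\label{parts}
\int_{\Sp^m}g(d)\,\Delta d\ge-\int_{\Sp^m}g'(d),\qquad 0\le g\in C^1_c(0,\pi/2).
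\end{equation}
Equality holds only if the singular part vanishes on $\{g(d)>0\}$. The positive level sets of $d$ have measure zero, so $s\mapsto\vol T_s(E)$ is continuous for $s>0$.

Suppose $k\le m-1$, and let $V_0(s)$ be the volume of the $s$-tube around a great $k$-sphere. On $(0,\pi/2)$, the derivative $V_0'$ is a constant multiple of $\sin^{m-k-1}s\,\cos^ks$. Hence
\begin{equation}\label{model}
V_0''=hV_0',\qquad h(s):=(m-k-1)\cot s-k\tan s.
\end{equation}

We also need an expansion of the distance. Let $\dist(x_0,y_0)=s\in(0,\pi/2)$, and let $e$ be the unit vector at $y_0$ pointing to $x_0$. For $\zeta,\xi\in\{x_0,y_0\}^\perp$ and $\sigma\in\R$, put $x=\exp_{x_0}\zeta$ and $y=\exp_{y_0}(\sigma e+\xi)$. Expanding $\cos\dist(x,y)=\langle x,y\rangle$ gives
\begin{equation}\label{expand}
\dist(x,y)=s-\sigma+\frac{\cot s}{2}\big(|\xi|^2+|\zeta|^2\big)-\frac{\langle\xi,\zeta\rangle}{\sin s}+O\big(|\sigma|^3+|\xi|^3+|\zeta|^3\big).
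\end{equation}

\subsection{Radial projection}
We use the following form of the Kneser--Poulsen inequality.

\begin{theorem}[Csik\'os \cite{C1,C2}]\label{csikos}
Suppose that the centers of finitely many balls in $\R^n$ or $\mathbb H^n$ move along piecewise analytic paths, and that all mutual distances are nonincreasing. Then the volume of the union is nonincreasing.
\end{theorem}

\begin{lemma}\label{project}
Let $A\subset M$ be compact with $\dist(b,A)\ge\rho$, and let $E\subset\Sp^m$ be the set of directions from $b$ to $A$. Then
\begin{equation}\label{polar}
\vol T_r(A)\ge\vol T_r(\exp_b\rho E)=\int_0^\infty\vol T_{\alpha(t)}(E)\,\mathfrak s(t)^m\,dt.
\end{equation}
Here $\mathfrak s(t)=t$ in $\R^n$ and $\mathfrak s(t)=\sinh t$ in $\mathbb H^n$. The number $\alpha(t)\in[0,\infty]$ does not depend on $E$, and it decreases continuously and strictly to $0$ as $t\uparrow\rho+r$.
\end{lemma}

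\begin{proof}
Let $\pi_\tau$ be the nearest point projection onto the closed ball of radius $\tau$ about $b$. It is $1$-Lipschitz, and $\pi_{\tau'}=\pi_{\tau'}\circ\pi_\tau$ for $\tau'<\tau$. For finite $F\subset A$, Theorem \ref{csikos} therefore gives
\[
\vol T_r(A)\ge\vol T_r(F)\ge\vol T_r(\pi_\rho F).
\]
Letting $\pi_\rho F$ increase to a dense subset of $\exp_b\rho E$ proves the inequality.

By the law of cosines, $\dist(\exp_btx,\exp_b\rho y)<r$ holds exactly when $\dist(x,y)$ is less than a number $\alpha(t)$ with the stated properties. Polar coordinates give the equality.
\end{proof}

\section{Hulls in space-time}\label{s3}

\subsection{Barriers and the maximum principle}
For a smooth function $\eta(x,t)$ on an open subset of $\Sp^m\times\R$, set
\[
\cP\eta:=\min_P\tr_P\nabla^2\eta-\partial_t\eta,
\]
where $P$ runs over the $k$-planes in $T_x\Sp^m$. If $\Theta$ is smooth, convex and nondecreasing in each variable, then
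\[
\cP\,\Theta(\eta_1,\eta_2)\ge\partial_1\Theta\,\cP\eta_1+\partial_2\Theta\,\cP\eta_2.
\]
In particular, the condition $\cP\eta>0$ is preserved by a \emph{regularized maximum}. By this we mean such a $\Theta$ with $\partial_1\Theta+\partial_2\Theta=1$ and $\max\le\Theta\le\max+\epsilon$, which equals the maximum when its arguments differ by at least $\epsilon$.

\begin{definition}
A \emph{barrier} for a compact set $E\subset\Sp^m$ is a function $\psi\in C^\infty(\Sp^m\times\R)$ with $\cP\psi>0$ everywhere and $\psi(\cdot,0)<0$ on $E$. The \emph{hull} of $E$ is the closed set
\[
K=K(E):=\{(x,t)\in\Sp^m\times[0,\infty):\psi(x,t)\le0\text{ for every barrier }\psi\}.
\]
Its time slices are denoted by $K_t$.
\end{definition}

Barriers of the form $\psi_0(x)-Ct$ show that $K_0=E$. Every barrier is negative on $K$, since a small constant may be added to it. By taking regularized maxima, every compact subset of $(\Sp^m\times[0,\infty))\setminus K$ admits a barrier which is positive on it.

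The next lemma is an analogue of Rossi's local maximum principle \cite{R}.

\begin{lemma}\label{max}
If $\eta$ is smooth and $\eta|_K$ has a local maximum at $(x_0,t_0)$ with $t_0>0$, then $\cP\eta(x_0,t_0)\le0$.
\end{lemma}

\begin{proof}
Suppose not. After subtracting a term of fourth order and adding a constant, we find a compact neighborhood $U\subset\{t>0\}$ of $(x_0,t_0)$ such that
\[
\cP\eta>0\text{ on }U,\qquad\eta(x_0,t_0)>0,\qquad\eta<0\text{ on }K\cap\partial U.
\]
Choose a barrier $\psi$ which is positive on $\partial U\cap\{\eta\ge0\}$. Let $\chi$ be smooth and convex, zero on $(-\infty,0]$ and positive on $(0,\infty)$. For large $\lambda$ and small $\epsilon>0$, the function $\psi_1=\lambda\chi(\psi)-\epsilon(1+t)$ is a barrier with $\psi_1>\eta$ on $\partial U$. Inside $U$, replace $\psi_1$ by a regularized maximum of $\psi_1$ and $\eta$. This gives a barrier which is positive at $(x_0,t_0)\in K$, a contradiction.
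\end{proof}

\begin{corollary}\label{comp}
The hull has the following properties.
\begin{itemize}
\item[(i)] Let $U$ be a closed ball in $\Sp^m$ or all of $\Sp^m$, let $0\le t_0<t_1$, and let $\cP\eta\ge0$ on $U\times[t_0,t_1]$. If $\eta\le0$ at the points of $K$ in $(U\times\{t_0\})\cup(\partial U\times[t_0,t_1])$, then $\eta\le0$ on $K\cap(U\times[t_0,t_1))$.
\item[(ii)] If $K_T=\emptyset$, then $K_t=\emptyset$ for all $t\ge T$.
\end{itemize}
\end{corollary}

\begin{proof}
For (i), apply Lemma \ref{max} at a positive maximum of $\eta-\epsilon/(t_1-t)$. For (ii), apply it to $\eta=-t$ at the first time after $T$ with a nonempty slice.
\end{proof}

\subsection{Cohomology of hulls}
We call $E$ \emph{immortal} if $K_t\ne\emptyset$ for all $t\ge0$. Cohomology has integer coefficients.

\begin{lemma}\label{morse}
If $E$ is not immortal, then $K$ is compact and $\check H^j(K)=0$ for all $j\ge k$.
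\end{lemma}

\begin{proof}
By Corollary \ref{comp}(ii), $K\subset\Sp^m\times[0,T)$ for some $T$. Let $U$ be an open neighborhood of $K$ in $\Sp^m\times\R$. Choose a barrier $\psi$ which is positive on $(\Sp^m\times[0,T])\setminus U$ and on $\Sp^m\times\{T\}$. By Sard's theorem we may assume that $0$ is a regular value of $\psi$. For small $\delta>0$, the open set
\[
O:=\{\psi<0,\ -\delta<t<T\}
\]
satisfies $K\subset O\subset U$. By continuity of \v Cech cohomology, it suffices to show that $H^j(O)=0$ for $j\ge k$.

For $\lambda>0$, the function $f=-\log(-\psi)-\lambda\log(t+\delta)$ is proper and bounded below on $O$. At a critical point of $f$,
\[
\nabla\psi=0,\qquad\frac{\partial_t\psi}{|\psi|}=\frac{\lambda}{t+\delta}.
\]
Thus $|\psi|\le C/\lambda$ there. Since $0$ is a regular value, for large $\lambda$ we get $\partial_t\psi\ge c>0$, with $c$ independent of $\lambda$. Because $\cP\psi>0$, the $k$-th smallest eigenvalue of $\nabla^2\psi$ is at least $c/k$. So $\nabla^2\psi\ge c/k$ on a subspace $W\subset T_x\Sp^m$ of dimension $m-k+1$. The space-time Hessians at the critical point satisfy
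\[
|\psi|\operatorname{Hess}f\ge\operatorname{Hess}\psi+\frac{(\partial_t\psi)^2}{|\psi|}\,dt^2\ge\operatorname{Hess}\psi+\frac{c\lambda}{T+\delta}\,dt^2.
\]
As $\operatorname{Hess}\psi$ is bounded on $O$, the right side is positive definite on $W\oplus\R\partial_t$ once $\lambda$ is large.

Hence, at every point of $O$, either $df\ne0$ or $\operatorname{Hess}f$ has at least $m-k+2$ positive eigenvalues. This condition is open in the strong $C^2$ topology. Therefore $f$ can be approximated by a proper Morse function, bounded below, whose indices are at most $k-1$. By \cite[Theorem 3.5]{Mi}, $O$ is homotopy equivalent to a CW complex of dimension at most $k-1$.
\end{proof}

\begin{proposition}\label{select}
Let $A,B\subset M$ be linked, with $\dim B\le m-k$. Then $E_b:=G(A\times\{b\})$ is immortal for some $b\in B$. If $k=m$, then $E_b=\Sp^m$ for some $b\in B$.
\end{proposition}

\begin{proof}
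A barrier for $E_b$ is also a barrier for $E_{b'}$ when $b'$ is close to $b$. Consequently
\[
\mathcal K:=\{(x,t,b):b\in B,\ (x,t)\in K(E_b)\}
\]
is closed. Suppose that no $E_b$ is immortal. The compact sets $\{b:K_T(E_b)\ne\emptyset\}$ decrease with $T$ and have empty intersection. So one of them is empty, and $\mathcal K$ is compact.

Lemmas \ref{morse} and \ref{leray}, applied to the projection $\mathcal K\to B$, give $\check H^m(\mathcal K)=0$. But $G$ factors through $\mathcal K$ by $(a,b)\mapsto(G(a,b),0,b)$. This contradicts the linking assumption.

If $k=m$, apply the same argument to $\{(x,b):x\in E_b\}$. Here one uses that a proper compact subset of $\Sp^m$ has no \v Cech cohomology in degrees $\ge m$.
\end{proof}

\section{Sharp tube inequalities}\label{s4}

In the first two subsections, $1\le k\le m-1$ and $E\subset\Sp^m$ is immortal. Set
\[
d(x,t):=\dist(x,K_t),\qquad V(s,t):=\vol T_s(K_t).
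\]
Since $K$ is closed, $d$ is lower semicontinuous.

\subsection{Estimates of the distance function}

\begin{lemma}\label{rough}
For every $x$, the function $t\mapsto e^{-kt}\cos d(x,t)$ is nonincreasing. Moreover $d\le\pi/2$, and $V(s,t)\to\vol\Sp^m$ as $s\uparrow\pi/2$, uniformly in $t$.
\end{lemma}

\begin{proof}
We have $\cos d(x,t)=\max_{y\in K_t}\langle x,y\rangle$, and $\eta(y,t)=e^{-kt}\langle x,y\rangle$ satisfies $\cP\eta=0$. Corollary \ref{comp}(i) gives the first claim. If $\cos d(x,t)$ were negative at some time, it would tend to $-\infty$. Hence $d\le\pi/2$.

It follows that $0$ lies in the convex hull of $K_t$. By Carath\'eodory's theorem, $0$ is a convex combination $\sum_{i=0}^{m+1}\lambda_iy_i$ with $y_i\in K_t$ and $\lambda_0\ge1/(m+2)$. Then $|\langle x,y_0\rangle|\le(m+2)\cos d(x,t)$ for all $x$. So $\{d(\cdot,t)\ge s\}$ lies in a band of volume $O(\cos s)$.
\end{proof}

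Suppose that $d(\cdot,t)$ is twice differentiable at $x$ and that $d=d(x,t)\in(0,\pi/2)$. Let $N$ be the restriction of $\cot d\cdot I-\nabla^2d$ to $(\nabla d)^\perp$. Comparison with the distance from the nearest point gives $N\ge0$ and $\nabla^2d(\nabla d,\nabla d)\le0$. Let $\nu_1\ge\dots\ge\nu_{m-1}\ge0$ be the eigenvalues of $N$, and put
\[
\Xi:=\sum_{i=1}^k\Big(\frac1{\nu_i\sin^2d}-\cot d\Big)\in(-\infty,+\infty].
\]

\begin{proposition}\label{key}
At every such point,
\begin{equation}\label{keyineq}
\liminf_{\tau\downarrow0}\frac{d(x,t+\tau)-d(x,t)}{\tau}\ \ge\ \Xi\ \ge\ \cos^2d\,\big(\Delta d-h(d)\big).
\end{equation}
If the second inequality is an equality, then $\Delta d=h(d)$. In that case the eigenvalues of $\nabla^2d$ on $(\nabla d)^\perp$ are $-\tan d$, with multiplicity $k$, and $\cot d$, with multiplicity $m-k-1$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Since $\Delta d\le(m-1)\cot d-\sum_i\nu_i$, we have
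\[
\cos^2d\,\big(\Delta d-h(d)\big)\le k\cot d-\cos^2d\sum_{i=1}^{m-1}\nu_i\le\sum_{i=1}^k\big(\cot d-\nu_i\cos^2d\big)\le\Xi.
\]
The last step is the inequality $(\nu\sin^2d)^{-1}+\nu\cos^2d\ge2\cot d$. Equality throughout forces $\nabla^2d(\nabla d,\nabla d)=0$, $\nu_i=(\sin d\cos d)^{-1}$ for $i\le k$, and $\nu_i=0$ for $i>k$. This proves the second inequality and its equality case.

\smallskip
\textbf{Step 2.} Denote the point by $(x_0,t_0)$ and put $s=d(x_0,t_0)$. By differentiability, $x_0$ has a unique nearest point $y_0\in K_{t_0}$. Use the coordinates $(\sigma,\xi)$ of (\ref{expand}) near $y_0$. Fix $\delta>0$ and define
\[
\kappa:=\cot s\cdot I-\frac{(N+\delta)^{-1}}{\sin^2s},\qquad\eta_0(y):=\sigma-\tfrac12\langle\kappa\xi,\xi\rangle.
\]
For $y\in K_{t_0}$ near $y_0$, take $\zeta=(N+\delta)^{-1}\xi/\sin s$ and $x=\exp_{x_0}\zeta$. Insert (\ref{expand}) and the Taylor expansion of $d(\cdot,t_0)$ into $d(x,t_0)\le\dist(x,y)$. The result is
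\[
\eta_0(y)\le-\tfrac\delta2|\zeta|^2+o(\sigma^2+|\xi|^2).
\]
Now $|\zeta|$ is comparable to $|\xi|$, and $\sigma=\eta_0+O(|\xi|^2)$. Hence $\eta_0<0$ on $K_{t_0}\setminus\{y_0\}$ near $y_0$.

\smallskip
\textbf{Step 3.} Let $\beta$ exceed the sum of the $k$ largest eigenvalues of $\kappa$, and set
\[
\eta:=\eta_0+\lambda\eta_0^2-\beta(t-t_0).
\]
At $y_0$, the Hessian $\nabla^2\eta$ is the direct sum of $-\kappa$ and $2\lambda\,d\sigma^2$. As $k\le m-1$, we can fix $\lambda>0$ so that $\cP\eta>0$ at $y_0$.

Choose a closed ball $U$ about $y_0$ on which $\cP\eta>0$, $\lambda|\eta_0|<1$, and the conclusion of Step 2 holds. At time $t_0$ we have $\eta\le0$ on $K_{t_0}\cap U$ and $\eta<0$ on $K_{t_0}\cap\partial U$. The latter persists for a short time because $K$ is closed. By Corollary \ref{comp}(i),
\begin{equation}\label{speed}
\eta_0\le\beta\tau\quad\text{on }K_{t_0+\tau}\cap U,\quad\text{for all small }\tau>0.
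\end{equation}

Let $\tau_j\downarrow0$ realize the lower limit in (\ref{keyineq}), which we may assume is not $+\infty$. Let $y_j\in K_{t_0+\tau_j}$ be nearest to $x_0$. Every limit point of $(y_j)$ is a point of $K_{t_0}$ nearest to $x_0$, so $y_j\to y_0$. By (\ref{expand}) with $\zeta=0$, for $y$ near $y_0$,
\[
\dist(x_0,y)=s-\eta_0+\frac{\langle(N+\delta)^{-1}\xi,\xi\rangle}{2\sin^2s}+O(|\eta_0|^3+|\xi|^3)\ge s-\eta_0-\eta_0^2.
\]
Together with (\ref{speed}), this gives $d(x_0,t_0+\tau_j)\ge s-\beta\tau_j-\beta^2\tau_j^2$ for large $j$. So the lower limit is at least $-\beta$. Let $\beta$ decrease to the sum of the $k$ largest eigenvalues of $\kappa$, and then let $\delta\downarrow0$.
\end{proof}

\subsection{Tubes around immortal sets}

\begin{theorem}\label{sphere}
We have $\vol T_s(E)\ge V_0(s)$ for all $s>0$. If equality holds on an interval $(0,\alpha_0)$, then $E$ is a great $k$-sphere.
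\end{theorem}

\begin{proof}
By Lemma \ref{rough}, only $s<\pi/2$ needs attention. Put $Z(s,t):=V(s,t)-V_0(s)$.

\smallskip
\textbf{Step 1.} Let $0\le g\in C^2_c(0,\pi/2)$. Set $\varphi(s)=g(s)/\cos^2s$, $\Phi(s)=\int_s^{\pi/2}\varphi$, and
\[
F(t):=\int_{\Sp^m}\Phi(d(x,t))\,dx=\int_0^{\pi/2}\varphi(s)V(s,t)\,ds.
\]
The quantity $\Phi(d)$ is a nondecreasing Lipschitz function of $\cos d$. By Lemma \ref{rough}, its forward difference quotients in $t$ are bounded above by a constant $C$. They are nonpositive where $d=0$ or $d=\pi/2$. Fatou's lemma, (\ref{keyineq}) and (\ref{parts}) therefore bound the upper right derivative of $F$:
\begin{equation}\label{chain}
\begin{split}
D^+F(t)&\le-\int_{\Sp^m}\varphi(d)\,\Xi\le-\int_{\Sp^m}g(d)\big(\Delta d-h(d)\big)\\
&\le\int_{\Sp^m}(g'+hg)(d)=-\int_0^{\pi/2}(g'+hg)'\,Z(s,t)\,ds.
\end{split}
\end{equation}
In the last equality, the contribution of $V_0$ vanishes by (\ref{model}). Since $F(t)-Ct$ is nonincreasing, (\ref{chain}) may be integrated in $t$. With primes denoting derivatives in $s$, we obtain
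\begin{equation}\label{pde}
Z''-hZ'\le-\frac{\partial_tZ}{\cos^2s}
\end{equation}
in the sense of distributions on $(0,\pi/2)\times(0,\infty)$.

\smallskip
\textbf{Step 2.} Let $Z_\epsilon(s,t)=\int Z(s,t+\tau)\chi_\epsilon(\tau)\,d\tau$, where $\chi_\epsilon$ is a smooth probability density supported in $(0,\epsilon)$. Then $Z_\epsilon$ and $\partial_tZ_\epsilon$ are bounded and continuous. For each $t\ge0$, the function $Z_\epsilon$ satisfies (\ref{pde}) as a distribution in $s$.

Fix $0<s_1<s_2<\pi/2$ and a solution $q\ge0$ of $q''-hq'=-2/\cos^2s$ on $[s_1,s_2]$. For $\delta>0$, the function
\[
Y:=Z_\epsilon+\delta\big(t+q(s)\big)
\]
attains its minimum over $[s_1,s_2]\times[0,\infty)$ at some $(s_0,t_0)$. There $\partial_tY\ge0$, also when $t_0=0$. Hence $-\partial_tZ_\epsilon(s,t_0)\le3\delta/2$ for $s$ near $s_0$, and so $Y''-hY'\le-\delta/2$ for these $s$. By (\ref{model}), $Y(\cdot,t_0)$ is then a strictly concave function of $V_0(s)$ near $s_0$. This forces $s_0\in\{s_1,s_2\}$.

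Letting $\delta\downarrow0$, we get
\[
Z_\epsilon\ge-\max\Big\{V_0(s_1),\ \sup_t\big(\vol\Sp^m-V(s_2,t)\big)\Big\}\quad\text{on }[s_1,s_2]\times[0,\infty).
\]
By Lemma \ref{rough}, the right side tends to $0$ as $s_1\downarrow0$ and $s_2\uparrow\pi/2$. Thus $Z_\epsilon\ge0$. Lower semicontinuity of $d$ gives $\limsup_{\tau\downarrow0}V(s,t+\tau)\le V(s,t)$, so $Z\ge0$ everywhere. The case $t=0$ is the desired inequality.

\smallskip
\textbf{Step 3.} Suppose that $Z(\cdot,0)=0$ on $(0,\alpha_0)$, where we may assume $\alpha_0<\pi/2$. Take $0<s_1<s_2<\alpha_0$ and $g=(s-s_1)_+^3(s_2-s)_+^3$. Then $-(g'+hg)'\le C\varphi$, because $g''$ is the dominant term near $s_1$ and $s_2$. Since $Z\ge0$, the integrated form of (\ref{chain}) and Gronwall's lemma give $\int\varphi Z(\cdot,t)=0$ for all $t$. So $F$ is constant, and (\ref{chain}) is a chain of equalities at $t=0$.

By the equality cases of (\ref{parts}) and Proposition \ref{key}, the function $d(\cdot,0)$ solves $\Delta d=h(d)$ weakly on $\{s_1<d<s_2\}$. It is therefore smooth there. For $s\in(s_1,s_2)$, the level set $\{d=s\}$ is a nonempty closed hypersurface with principal curvatures $-\tan s$ and $\cot s$, of multiplicities $k$ and $m-k-1$.

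A closed connected hypersurface of $\Sp^m$ with at most two distinct principal curvatures, both constant, is a round sphere or a standard product of two spheres (Cartan; see \cite[Chapter 3]{CR}). Hence each component of $\{d=s\}$ is a boundary component of the $s$-tube around a great $k$-sphere $\Sigma$, with $\nabla d$ pointing away from $\Sigma$. The nearest points $\exp_x(-s\nabla d)\in E$ fill $\Sigma$, so $\Sigma\subset E$. Since $E$ and $\Sigma$ have small tubes of equal volume, $E=\Sigma$.
\end{proof}

\subsection{Tubes around linked sets}

\begin{proof}[Proof of Theorem \ref{main}]
(a) By Proposition \ref{select} and Theorem \ref{sphere}, there is $b\in B$ such that every tube around $E_b$ is at least as large as the corresponding tube around a great $k$-sphere. For $k=m$ this holds because $E_b=\Sp^m$. When $E$ is a great $k$-sphere, the integral in (\ref{polar}) equals $\cV_k(\rho,r)$. So Lemma \ref{project} gives (\ref{tube}).

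(b) If equality holds, then (\ref{polar}) and the equality case of Theorem \ref{sphere} show that $E_b$ is a great $k$-sphere. Thus $A$ lies in a totally geodesic $(k+1)$-plane $\Pi$ through $b$ and meets every ray from $b$ in $\Pi$. Let $S\subset\Pi$ be the sphere of radius $\rho$ about $b$, and suppose that $A\ne S$. We claim that
\begin{equation}\label{strict}
\vol_{k+1}\big(\Pi\cap T_{r'}(A)\big)>\vol_{k+1}\big(\Pi\cap T_{r'}(S)\big),\qquad\forall\,r'>0.
\end{equation}
If $S\subset A$, this is clear, since $A$ also has a point at distance greater than $\rho$ from $b$.

Otherwise, let $R(x)\ge\rho$ be the distance from $b$ to the first point of $A$ in the direction $x$. Then $R>\rho$ on a nonempty open set of directions. Along the ray in the direction $x$, the tube $T_{r'}(A)$ contains the interval $\big((R(x)-r')_+,R(x)+r'\big)$. The integral of $\mathfrak s^k$ over this interval increases strictly with $R(x)$. This proves (\ref{strict}).

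For $k=m$, (\ref{strict}) already contradicts equality. For $k<m$, use Fermi coordinates around $\Pi$. A point at distance $u<r$ from $\Pi$ lies in $T_r(A)$ exactly when its foot point lies in $T_{r'}(A)$, where $r'>0$ depends only on $u$ and $r$. The volume density depends only on $u$. Integrating (\ref{strict}) gives $\vol T_r(A)>\cV_k(\rho,r)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fill}]
Identify $M$ with $\R^n$ by normal coordinates. Let $z$ be a polyhedral $k$-cycle in $T_a(A)$ which does not bound in $T_b(A)$. For $a<b'<b$, choose a compact polyhedron $Q$ with $T_{b'}(A)\subset Q\subset T_b(A)$. By Alexander duality, $M\setminus Q$ contains a reduced polyhedral $(n-k-1)$-cycle $z'$ whose linking number with $z$ is nonzero in $\mathbb F$.

The supports $|z|$ and $|z'|$ are linked, and their distance is at least $b'-a$. Since $T_{r-a}(|z|)\subset T_r(A)$, Theorem \ref{main} gives $\vol T_r(A)\ge\cV_k(b'-a,r-a)$. Let $b'\uparrow b$. For the last assertion, take $b=\rho$ and $a$ small.
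\end{proof}

\begin{proof}[Proof of Corollary \ref{limits}]
For the first assertion, divide (\ref{tube}) by the volume of an $(n-k)$-ball of radius $r$ and let $r\downarrow0$.

For the second, let $D$ be the convex hull of $S^k_\rho$. For $r>\rho$ we have $T_r(S^k_\rho)\supset T_{\sqrt{r^2-\rho^2}}(D)$, so
\[
\vol T_r(\operatorname{conv}A)\ge\vol T_{\sqrt{r^2-\rho^2}}(D).
\]
Expand both sides by Steiner's formula as $r\to\infty$. The coefficients of $r^{n-1}$ give $w(A)\ge w(D)$. Finally, $w(D)$ is $2\rho$ times the mean length of the projection of a unit vector onto $\R^{k+1}$, which is the stated value.
\end{proof}

\section{Examples}\label{s5}

The first example shows that the constants in Theorem \ref{main} and Corollary \ref{limits} are attained.

\begin{example}
Let $A=S^k_\rho$, with center $o$, lie in the $(k+1)$-plane $\Pi$. Let $\Pi^\perp$ be the totally geodesic orthogonal complement of $\Pi$ at $o$. Consider the half-space spanned by $\Pi^\perp$ and a ray from $o$ in $\Pi$. Let $B$ be the boundary of the half-ball of radius $2\rho$ about $o$ in this half-space. The half-ball meets $A$ transversally in one point, so $A$ and $B$ are linked. Moreover $\dim B=n-k-1$ and $\dist(A,B)=\rho$.
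\end{example}

For curves, (\ref{gehring}) follows from Crofton's formula once $A$ meets every plane through some point of $B$. That property is too weak for (\ref{tube}).

\begin{example}
Let $A\subset\R^3$ be a semicircle of radius $\rho$ about $o$, traversed forth and back. This closed curve has length $2\pi\rho$, stays at distance $\rho$ from $o$, and meets every plane through $o$. Nevertheless, for $0<r\le\rho$,
\[
\vol T_r(A)=\pi^2\rho r^2+\tfrac43\pi r^3<2\pi^2\rho r^2=\cV_1(\rho,r).
\]
\end{example}

\begin{example}
A single point is linked with a sphere of radius $\rho$ around it, for every $\rho$. Hence the assumption $\dim B\le n-k-1$ cannot be dropped, and Theorem \ref{main} does not extend to $k=0$.
\end{example}

\appendix
\section{Cohomology of compact families}\label{app}

\begin{lemma}\label{leray}
Let $\pi:X\to B$ be a continuous map of compact metric spaces with $\dim B\le l$. If $\check H^j(\pi^{-1}(b))=0$ for all $b\in B$ and all $j\ge k$, then $\check H^j(X)=0$ for all $j\ge k+l$.
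\end{lemma}

\begin{proof}
We use three standard facts of sheaf theory \cite[Chapter II]{Go}. First, the Leray spectral sequence with $E_2^{p,q}=H^p(B;R^q\pi_*\mathbb Z)$ converges to $\check H^{p+q}(X)$. Second, since $\pi$ is proper, the stalk of $R^q\pi_*\mathbb Z$ at $b$ is $\check H^q(\pi^{-1}(b))$. Third, the cohomology of $B$ with coefficients in any sheaf vanishes above degree $\dim B$. Thus $E_2^{p,q}=0$ unless $p\le l$ and $q\le k-1$.
\end{proof}

\end{document}
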